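# Randall's equivalences to the triangulation conjecture, and the Rokhlin invariant of torsion classes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Randall stated eight equivalent forms of the Triangulation Conjecture. We derive the first seven from a single one-line lemma. The published argument for the eighth has a gap, and any correct proof must exclude homology cobordism classes of order four with Rokhlin invariant one. We complete the theorem by showing that every homology 3-sphere of Rokhlin invariant one has infinite order in the homology cobordism group.

## 1. Introduction

Let $\Theta$ be the homology cobordism group of oriented integral homology 3-spheres, and $\mu:\Theta\to\mathbb Z/2$ the Rokhlin homomorphism. Let $\delta$ be the Bockstein operator of
$$0\to\ker\mu\to\Theta\to\mathbb Z/2\to0 .$$
Write $ks\in H^4(B\mathrm{TOP};\mathbb Z/2)$ for the Kirby–Siebenmann class, $\widehat{ks}$ for its version relative to $B\mathrm{PL}$, and $\iota$ for the fundamental class of $K(\mathbb Z/2,4)$. The classes $\delta ks$, $\delta\widehat{ks}$ and $\delta\iota$ classify principal fibrations
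$$\pi:BH\to B\mathrm{TOP},\qquad (BH,B\mathrm{PL})\to(B\mathrm{TOP},B\mathrm{PL}),\qquad K(\Theta,4)\to K(\mathbb Z/2,4).$$

Manifolds are closed and connected unless stated otherwise. PL structures (combinatorial triangulations) are counted up to PL concordance, as in [KS]. The Triangulation Conjecture (TC) says that every topological manifold of dimension at least 5 has a simplicial triangulation.

**Theorem A** (stated in [R, Theorem 3.1]). *Each of the following is equivalent to TC.*

1. *One (equivalently, each) of the three classes above vanishes. Equivalently, one (each) of the three fibrations has a section.*
2. *The map $f:S^4\cup_2e^5\to B\mathrm{TOP}$ extending the element of order two in $\pi_4B\mathrm{TOP}$ lifts to $BH$.*
3. *$Sq^1\pi^*ks\ne0$ in $H^5(BH;\mathbb Z/2)$.*
4. *Some (equivalently, every) manifold $M$ of dimension at least 5 with $Sq^1ks(M)\neq0$ is triangulable.*
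5. *Let $N$ be a simply connected 4-manifold with $ks(N)=0$ and $b_2(N)>0$. Every homeomorphism $g$ between distinct PL structures on $N\times\mathbb{RP}^2$ with $ks(g)\ne0$ is homotopic to a PL map with acyclic point inverses.*
6. *On every PL manifold of dimension at least 5, all PL structures are concordant as simplicial triangulations.*
7. *The two PL structures on $\mathbb{RP}^5$ are simplicially concordant.*
8. *Every stably fibre homotopically trivial manifold of dimension at least 5 is triangulable.*

### Previous results

For $m\geq1$, consider the statement
$$(S_m)\qquad\text{there is } y\in\Theta \text{ with } my=0 \text{ and } \mu(y)=1 .$$
Galewski–Stern [GS] and Matumoto [Mat] proved that TC is equivalent to $(S_2)$. Manolescu [M1] disproved $(S_2)$.

The only argument for Theorem A that I know of is Randall's. Its step (8) ⇒ TC is invalid, and Manolescu's theorem does not repair it, because (8) already follows from $(S_4)$. This is explained in Section 4.

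Whether $(S_m)$ fails for every $m$ was raised in [Q] and [M3, §3]. Infinite order is known for special families of homology spheres; see for example [Sa, LRS, U]. To my knowledge, even the case $m=4$ was open in general.

### What is new

First, one evaluation lemma (Lemma 1) proves that each of (1)–(7) implies TC. It replaces Randall's separate arguments, which use a Serre exact sequence, a non-extendable character of $\ker\mu$, universal examples and stunted projective spaces. This part uses no gauge theory.

Second, we prove the following, which supplies the missing implication for (8).

**Theorem B.** *The Rokhlin homomorphism vanishes on the torsion subgroup of $\Theta$. That is, $(S_m)$ is false for every $m\ge 1$.*

The proof of Theorem B is longer than the invalid paragraph it replaces. From gauge theory it uses only the existence and formal properties of the Seiberg–Witten Floer spectrum. It does not use Manolescu's invariant $\beta$ or his disproof of $(S_2)$.

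## 2. Proof of Theorem A

We use the following classical facts, which are also Randall's starting point. In (O1) and (O2), manifolds have dimension at least 5.

**(O1)** [KS] A manifold $M$ has a PL structure if and only if $ks(M)=0$. Its PL structures then form a torsor under $H^3(M;\mathbb Z/2)$. The invariant $ks(g)$ of a homeomorphism of PL manifolds is the difference of the two structures that $g$ compares. Also $\pi_4B\mathrm{TOP}=\mathbb Z\oplus\mathbb Z/2$, and $ks$ is nonzero on the element of order two.

**(O2)** [GS, Mat], [Ran, §5] A manifold $M$ is triangulable if and only if $\delta ks(M)=0$. There are two relative forms. Two PL structures with difference $x$ are simplicially concordant if and only if $\delta x=0$. A homeomorphism $g$ of PL manifolds is homotopic to a PL map with acyclic point inverses if and only if $\delta ks(g)=0$.

**(O3)** [KS, Theorem 15.1, p. 328] Let $F/\mathrm{TOP}$ be the classifying space for stable topological bundles with a fibre homotopy trivialization. Its Postnikov 4-stage is $K(\mathbb Z/2,2)\times K(\mathbb Z,4)$, and $ks$ pulls back to $\iota_2^2+\iota_4 \bmod 2$.

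**Lemma 1.** *Let $x\in H^n(B;\mathbb Z/2)$ and $c\in H_n(B;\mathbb Z)$ satisfy $\delta x=0$, $mc=0$ and $\langle x,c\rangle=1$. Then $(S_m)$ holds.*

*Proof.* Lift $x$ to $\tilde x\in H^n(B;\Theta)$ and take $y=\langle\tilde x,c\rangle$. ∎

The integral homology classes killed by 2 are exactly the Bocksteins of mod 2 classes. Hence
$$Sq^1x\neq0\iff \langle x,c\rangle=1\text{ for some integral class $c$ with }2c=0. \tag{$*$}$$

To produce manifolds we use a standard doubling trick, a version of which also appears in [R].

**Lemma 2.** *Let $\xi:B\to B\mathrm{TOP}$ with $B$ connected. Suppose $\xi^*ks$ is nonzero on an integral class $c$ with $mc=0$. Then there is a manifold $M$ of dimension at least 5, with stable tangent bundle pulled back from $\xi$, such that $ks(M)$ is nonzero on an integral class killed by $m$.*

*Proof.* A finite complex carries $c$ and the relation $mc=0$. So we may take $B$ to be an open regular neighbourhood of a finite connected complex in a Euclidean space of large dimension. Represent $\xi$ by an $\mathbb R^q$-bundle. Its total space is an open manifold, homotopy equivalent to $B$, with stable tangent bundle $\xi$.

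By topological handle theory [KS, Essay III], some compact connected codimension-zero submanifold $W$ carries $c$ and the relation $mc=0$. Take its double $M=\partial(W\times[0,1])$. It contains $W$, and its stable tangent bundle is pulled back from $W$. ∎

**$(S_2)$ implies TC and (1)–(8).** If $(S_2)$ holds, then $\mu$ splits, so $\delta=0$. This gives (1) and (2), and by (O2) it gives TC and (4)–(8). For (3), we have $Sq^1ks\ne0$ by (O1) and $(*)$, and a section of $\pi$ makes $\pi^*$ injective.

**Each of TC and (1)–(7) implies $(S_2)$.** Manifolds as in (4) exist, by Lemma 2 applied to $f$ and by $(*)$. Homeomorphisms as in (5) exist by (O1), since
$$H^3(N\times\mathbb{RP}^2;\mathbb Z/2)=H^2(N;\mathbb Z/2)\times a\neq0 .$$
Here $a$ denotes the degree-one generator for a real projective space.

Now TC implies (4), and (6) implies (7). Every form of (1) implies (2): a principal fibration has a section exactly when its class vanishes, and each of the three classes pulls back to $\delta ks$.

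In the five remaining cases, apply Lemma 1 with $m=2$ to the data below. In each row, $\delta x=0$ by the definition of $BH$ or by (O2).

| Hypothesis | $B$ | $x$ | $c$ |
|---|---|---|---|
| (2) | $S^4\cup_2e^5$ | $f^*ks$ | $[S^4]$ |
| (3) | $BH$ | $\pi^*ks$ | given by $(*)$ |
| (4) | $M$ | $ks(M)$ | given by $(*)$ |
| (5) | $N\times\mathbb{RP}^2$ | $ks(g)=v\times a$ | $w\times[\mathbb{RP}^1]$, where $\langle v,w\rangle=1$ |
| (7) | $\mathbb{RP}^5$ | $a^3$ | $[\mathbb{RP}^3]$ |

**Statement (8).** The image of $[\mathbb{CP}^2]$ under the essential map $\mathbb{CP}^2\to K(\mathbb Z/2,2)$ is a torsion class, since the target is rationally acyclic. The class $\iota_2^2$ is nonzero on it. By (O3), $ks$ is therefore nonzero on a torsion class in $H_4(F/\mathrm{TOP};\mathbb Z)$.

Lemma 2 now gives a stably fibre homotopically trivial manifold $M$ with $ks(M)$ nonzero on a torsion class. By Lemma 1 and Theorem B, $\delta ks(M)\neq0$. So (8) and TC are both false, and in particular they are equivalent. This proves Theorem A, given Theorem B. ∎

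## 3. Proof of Theorem B

We attach a sign to a hypothetical torsion class of Rokhlin invariant one. Inversion reverses the sign, while passing to an odd multiple preserves positivity. The inverse of a torsion class is one of its odd multiples, so this is a contradiction.

The framework of local equivalence is Stoffregen's [St], and K-theory was applied to Floer spectra in [M2]. The use of an involution on a circle-equivariant theory, together with a notion of positivity, is in the spirit of [HM, DHST]. The new ingredient is Lemma 3.

### 3.1. Mod 2 K-theory and a twisted involution

Let $\mathbb T\subset\mathbb C$ be the unit circle, and let $G=\mathrm{Pin}(2)=\mathbb T\cup j\mathbb T\subset\mathbb H$. We work with genuine $G$-spectra [LMS] and write $D$ for Spanier–Whitehead duality.

Let $\mathcal C$ be the class of spectra built from $S^0$ and $G_+$ by finitely many shifts and cofibres. It is closed under $\wedge$ and $D$, since $G_+\wedge G_+$ and $DG_+$ are finite wedges of shifts of $G_+$.

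Equivariant K-theory $KU_G$ has Thom isomorphisms for complex equivariant bundles. Its coefficients at a closed subgroup are the representation ring in even degrees and zero in odd degrees [Se]. Let $k=KU_G/2$ be the cofibre of multiplication by 2, and put
$$k_i(X)=\pi_i^{\mathbb T}(k\wedge X),\qquad R=k_0(S^0)=\mathbb F_2[t^{\pm1}].$$
These groups are 2-periodic in $i$, and they are finitely generated $R$-modules when $X\in\mathcal C$. The Weyl group $G/\mathbb T$ acts on them by an involution $j$ with $j(tx)=t^{-1}j(x)$.

Since $\pi_1^Gk=0$, a $KU_G$-module map $k\to k$ is determined by its value on the unit. Hence $2\cdot\mathrm{id}_k=0$, and the identity extends to a module map $k\wedge_{KU_G}k\to k$. This gives natural $R$-bilinear products
$$k_i(X)\times k_l(X')\to k_{i+l}(X\wedge X'),\qquad j(xx')=j(x)j(x'),$$
which extend the product of $R$. We need neither associativity nor commutativity.

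Put
$$u=1+t,\qquad z=t+t^{-1}=t^{-1}u^2,\qquad \rho=t^{-1}j,\qquad d=1+\rho .$$
Then $R=\mathbb F_2[z]\oplus\mathbb F_2[z]\,t$, $\rho^2=1$ and $d^2=0$. For a finitely generated $R$-module $V$ with such an involution $j$, define
$$H(V)=\ker d/\operatorname{im}d,\qquad h(V)=\dim_{\mathbb F_2}H(V).$$
The number $h(V)$ is finite. Indeed $d$ is $\mathbb F_2[z]$-linear, and $z$ kills $H(V)$ because $dx=0$ implies $zx=d(tx)$.

**Lemma 3.** *For every $X\in\mathcal C$ we have $h(k_0(X))=h(k_1(X))$.*

*Proof.* For $\Gamma=G$ or $\mathbb T$, consider the cohomology theory $\mathcal K^n_\Gamma(W)=[W,\Sigma^nk\wedge X]^\Gamma$. Put $V^n=\mathcal K^n_{\mathbb T}(S^0)=k_{-n}(X)$.

Let $L$ be the tautological line bundle over the sphere $S^2$ of complex lines $\mathbb Cq\subset\mathbb H$. The group $G$ acts on $L$ by left multiplication. The circle $\mathbb T$ acts by scalars on the fibres, and $j$ covers the antipodal map. Let $Z_0\subset Z_1\subset Z_2$ be the Thom spaces of $L$ over the equatorial spheres $S^0\subset S^1\subset S^2$.

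*Step 1: invariant classes on $Z_2$.* We have $K_{\mathbb T}(S^2)=\mathbb Z[t^{\pm1},b]/(b^2)$, with $[L]=t(1+b)$ and $j(b)=-b$. The Thom class $\tau$ restricts on the zero section to $1-[L]$, which is not a zero divisor. The class $j\tau$ restricts to $1-[L]^{-1}$. Hence $j\tau=-[L]^{-1}\tau$.

Every element of $\mathcal K^n_{\mathbb T}(Z_2)$ is uniquely of the form $(x+by)\tau$ with $x,y\in V^n$. Since we work mod 2,
$$j\big((x+by)\tau\big)=\big(\rho x+b(\rho x+\rho y)\big)\tau .$$
Therefore
$$\text{if $(x+by)\tau$ is $j$-invariant, then } x=dy. \tag{3.1}$$

*Step 2: two spectral sequences.* The filtration $Z_0\subset Z_1\subset Z_2$ gives a three-column spectral sequence for each of $\mathbb T$ and $G$.

For $\mathbb T$, the Thom isomorphism identifies it with the Atiyah–Hirzebruch spectral sequence of $S^2$, with two cells in each dimension. Thus $E_1=C^*(S^2;V^*)$ and $d_2=0$. Since $b$ acts as zero on $E_1$, the involution $j$ acts there by the antipodal map on cells and by $\rho$ on coefficients.

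Each filtration quotient is induced from $\mathbb T$ to $G$, because $j$ exchanges its two cells. So restriction identifies the $E_1$-term for $G$ with the $j$-invariant cochains. These form the complex
$$V^*\xrightarrow{\ d\ }V^*\xrightarrow{\ d\ }V^* .$$
The next differential for $G$ is therefore a map
$$d_2:\ker(d|V^n)\longrightarrow V^{n-1}/dV^{n-1}.$$

*Step 3: the kernel and image of $d_2$.* If $d_2x=0$, then $x$ extends to a class in $\mathcal K_G^n(Z_2)$. The restriction of this class to $\mathbb T$ is $j$-invariant and has the form $(x+by)\tau$. By (3.1), $x\in dV^n$. So $H(V^n)$ is a quotient of $\operatorname{im}d_2$.

On the last column of $E_2$, restriction to $\mathbb T$ is a map
$$V^{n-1}/dV^{n-1}\to H^2(S^2;V^{n-1})=V^{n-1}.$$
It adds the values of an invariant cochain on the two hemispheres, so it equals $d$. Since $d_2=0$ for $\mathbb T$, we get $\operatorname{im}d_2\subset H(V^{n-1})$.

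Thus $h(V^n)\le h(V^{n-1})$ for all $n$. Periodicity gives equality. ∎

### 3.2. Framed spectra and duality

The space $\mathbb H$, with $\mathbb C$ acting on the right, is a complex representation of $G$. Its Euler class in $R$ is $z$. So there are $j$-equivariant Thom isomorphisms $k_i(X\wedge S^{n\mathbb H})\cong k_i(X)$ for all $n\in\mathbb Z$. The space $P=S^{\infty\mathbb H}$ satisfies
$$k_i(P\wedge X)=k_i(X)[u^{-1}],\qquad P\wedge G_+\simeq *,\qquad P\wedge P\simeq P .$$

A *framing* of $X\in\mathcal C$ is an equivalence $P\wedge X\simeq P$. It gives a $j$-equivariant map
$$e:k_0(X)\to R[u^{-1}]$$
that becomes an isomorphism after inverting $u$. Define an integer $\nu(X)$ and two finite $u$-power torsion modules by
$$\operatorname{im}e=u^{-\nu(X)}R,\qquad T_0(X)=\ker e,\qquad T_1(X)=k_1(X).$$

The functor $P\wedge-$ is a monoidal localization. So smash products and duals of framed spectra are framed, compatibly with evaluation and coevaluation. By bilinearity, $e(xx')=e(x)e(x')$.

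The spheres $S^{n\mathbb H}$ have natural framings. Under the Thom isomorphism, smashing with $S^{n\mathbb H}$ multiplies $e$ by $z^{-n}$. It thus adds $2n$ to $\nu$ and leaves $T_0$ and $T_1$ unchanged.

Call a $G$-map of framed spectra *local* if it commutes with $e$. Write $X\sim X'$ if there are local maps in both directions. The equivalence classes form an abelian group under $\wedge$, with inverse $D$. The integer $\nu(X)$ depends only on the class of $X$.

**Lemma 4.** *For framed $X$ and $X'$,*
$$h(T_0(DX))=h(T_1(X)),\qquad \nu(DX)=-\nu(X),\qquad \nu(X\wedge X')=\nu(X)+\nu(X').$$

*Proof.* Let $I$ be the cofibre of $S^0\to P$. Then $k_1(I)=0$, and $J=k_0(I)=R[u^{-1}]/R$ is a divisible, hence injective, $R$-module. The product and evaluation give a map
$$k_i(I\wedge DX)\to\operatorname{Hom}_R(k_{-i}(X),J) \tag{3.2}$$
of cohomology theories on finite $\mathbb T$-spectra $X$. It is an isomorphism for $S^0$, and for $S^{\mathbb C}$ by the Thom isomorphism. The cofibre sequence $\mathbb T_+\to S^0\to S^{\mathbb C}$ shows that it is an isomorphism for $\mathbb T_+$, and hence for all $X\in\mathcal C$. For these $X$ it is also $j$-equivariant.

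For framed $X$, the sequence $S^0\to P\to I$ gives an exact sequence
$$0\to k_1(I\wedge DX)\to k_0(DX)\xrightarrow{\ e\ }R[u^{-1}]\to k_0(I\wedge DX).$$
Under (3.2), the last map sends $p$ to the homomorphism $x\mapsto p\,e(x)\bmod R$. Its kernel is $u^{\nu(X)}R$, so $\nu(DX)=-\nu(X)$. Products give $\nu(X\wedge X')\ge\nu(X)+\nu(X')$. The same inequality for the duals gives equality.

The exact sequence also gives $T_0(DX)\cong\operatorname{Hom}_R(T_1(X),J)$. The module $J$ has the $\mathbb F_2$-basis $\{z^{-n},\,z^{-n}t: n\geq1\}$. Let $\lambda:J\to\mathbb F_2$ be the coefficient of $z^{-1}t$. It is $j$-invariant, since $j(t)=z+t$. It is nonzero on $u^{-1}=z^{-1}(1+z+t)$, which lies in every nonzero submodule of $J$.

Composing with $\lambda$ therefore gives a perfect pairing
$$T_0(DX)\times T_1(X)\to\mathbb F_2$$
for which $t$ and $j$ are self-adjoint. The adjoint of $\rho$ is $jt^{-1}=t\rho t^{-1}$. So the adjoint of $d$ is conjugate to $d$, and the two modules have the same value of $h$. ∎

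### 3.3. The sign

Let $X$ be framed with $\nu(X)=1$. The generator $u^{-1}$ of $\operatorname{im}e$ is fixed by $\rho$. Call $X$ *positive* if there is $x\in k_0(X)$ with
$$e(x)=u^{-1}\qquad\text{and}\qquad \rho x=x .$$

**Lemma 5.** *Let $\nu(X)=1$ and put $X'=DX\wedge S^{\mathbb H}$. Then $\nu(X')=1$, and exactly one of $X$ and $X'$ is positive.*

*Proof.* Lemma 4 gives $\nu(X')=-1+2=1$. Put $\varepsilon(X)=1$ if $X$ is positive, and $\varepsilon(X)=-1$ otherwise.

For $p,q\in\mathbb F_2[z]$ we have $d\big((p+qt)u^{-1}\big)=qzu^{-1}$. Hence $H(u^{-1}R)=\mathbb F_2$, generated by $u^{-1}$. The sequence $0\to T_0(X)\to k_0(X)\to u^{-1}R\to0$ thus gives a periodic exact sequence
$$\cdots\to H(T_0(X))\to H(k_0(X))\to\mathbb F_2\xrightarrow{\ \partial\ }H(T_0(X))\to\cdots .$$
The map $\partial$ vanishes exactly when $u^{-1}$ lifts to a $d$-cycle, that is, when $X$ is positive. So $h(k_0(X))=h(T_0(X))+\varepsilon(X)$. By Lemma 3,
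$$\varepsilon(X)=h(T_1(X))-h(T_0(X)).$$
Lemma 4, applied to $X$ and to $DX$, shows that replacing $X$ by $X'$ exchanges the two terms on the right. Hence $\varepsilon(X')=-\varepsilon(X)$. ∎

**Proposition 6.** *There is no framed $X$ and integer $q\ge0$ with $X^{\wedge(2q+2)}\sim S^{(q+1)\mathbb H}$.*

*Proof.* Suppose there is. Additivity of $\nu$ gives $\nu(X)=1$. The spectrum $X'=DX\wedge S^{\mathbb H}$ satisfies the same relation as $X$, and $X\sim DX'\wedge S^{\mathbb H}$. By Lemma 5, after exchanging the two if necessary, $X$ is positive and $X'$ is not.

Choose $x\in k_0(X)$ with $e(x)=u^{-1}$ and $jx=tx$. Put
$$y=t^qx^{2q+1}\in k_0\big(X^{\wedge(2q+1)}\big),$$
with any bracketing of the product. Then $jy=ty$ and $e(y)=t^qu^{-2q-1}=z^{-q}u^{-1}$.

The assumed relation gives a local map $X^{\wedge(2q+1)}\to X'\wedge S^{q\mathbb H}$. Apply this map to $y$, and then apply the Thom isomorphism. The result is a class $x'\in k_0(X')$ with $jx'=tx'$ and $e(x')=u^{-1}$. So $X'$ is positive, a contradiction. ∎

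### 3.4. Homology spheres

Let $\tilde{\mathbb R}$ be the sign representation of $G/\mathbb T$. A *space of type SWF at level $s$* is a finite pointed $G$-CW complex $W$ such that $W^{\mathbb T}$ is $G$-homotopy equivalent to $S^{s\tilde{\mathbb R}}$ and $G$ acts freely on $W\setminus W^{\mathbb T}$. Two formal desuspensions of such spaces are *locally equivalent* if there are stable $G$-maps in both directions that are $G$-homotopy equivalences on the $\mathbb T$-fixed sets.

We quote two facts from gauge theory. Both are surveyed in [M3, §3].

**(F1)** [M1, §3] The Floer spectrum of an integral homology sphere $Y$ is a formal desuspension
$$\mathrm{SWF}(Y)=\Sigma^{-n\mathbb H}\Sigma^{-s\tilde{\mathbb R}}W .$$
Here $W$ is of type SWF at level $s$, $n\in\frac12\mathbb Z$, and $2n\equiv\mu(Y)\pmod2$.

**(F2)** [M1], [St, §§2, 5] The assignment $Y\mapsto\mathrm{SWF}(Y)$ induces a homomorphism from $\Theta$ to the group of local equivalence classes under smash product.

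*Proof of Theorem B.* Suppose $Y$ has finite order and $\mu(Y)=1$. Choose $q\geq0$ with $(2q+2)[Y]=0$, and take $W,s,n$ from (F1).

The inclusion of the fixed set gives a map $S^0\to\Sigma^{-s\tilde{\mathbb R}}W$ whose cofibre is built from finitely many free cells. So $\Sigma^{-s\tilde{\mathbb R}}W$ lies in $\mathcal C$, and this map frames it. Since $\frac12-n$ is an integer,
$$X=S^{(\frac12-n)\mathbb H}\wedge\Sigma^{-s\tilde{\mathbb R}}W$$
is a framed spectrum. Formally, $\mathrm{SWF}(Y)=\Sigma^{-\frac12\mathbb H}X$.

By (F2), $X^{\wedge(2q+2)}$ is locally equivalent to $S^{(q+1)\mathbb H}$. The maps in this equivalence have degree $\pm1$ on the $\mathbb T$-fixed spheres. As we work mod 2, they commute with $e$. This contradicts Proposition 6. ∎

This completes the proofs of Theorems A and B.

## 4. The gap in the published proof of (8)

From (8), Randall deduces that $\iota_2^2$ lifts to a map $\phi:K(\mathbb Z/2,2)\to K(\Theta,4)$. He then takes
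$$\phi_*:\mathbb Z/2=[\mathbb{CP}^3,K(\mathbb Z/2,2)]\to[\mathbb{CP}^3,K(\Theta,4)]=\Theta$$
as a splitting of $\mu$ [R, (3.4)]. But $\phi_*$ need not be a homomorphism. The argument would apply equally to the non-split surjection $\mathbb Z/4\to\mathbb Z/2$. In that case the Pontryagin square $\mathfrak P$ is such a lift, and it sends the nonzero element of $H^2(\mathbb{CP}^3;\mathbb Z/2)$ to an element of order four.

In fact $(S_4)$ implies (8). By (O3), the class $\mathfrak P(\iota_2)+\iota_4$ lifts $ks$ to $\mathbb Z/4$ coefficients on $F/\mathrm{TOP}$. An element as in $(S_4)$ defines a homomorphism $\mathbb Z/4\to\Theta$, which turns this into a lift to $\Theta$ coefficients. Then $\delta ks=0$ on $F/\mathrm{TOP}$, and (8) follows from (O2). Since TC is false, every proof of Theorem A must therefore disprove $(S_4)$.

Finally, Theorem B gives the triangulation criterion anticipated in [Q] and [M3].

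**Corollary.** *A manifold $M$ of dimension at least 5 is triangulable if and only if $ks(M)$ is the reduction of an integral class.*

*Proof.* If $M$ is triangulable, then $ks(M)$ vanishes on the torsion of $H_4(M;\mathbb Z)$, by Lemma 1 and Theorem B. It therefore has an integral lift, by the universal coefficient theorem. Conversely, the homomorphism $\mathbb Z\to\Theta$ sending 1 to the Poincaré sphere turns an integral lift into a lift to $\Theta$. So $\delta ks(M)=0$. ∎
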